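\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sF}{\mathsf F}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\tm}{\tilde\mu}
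\newcommand{\gn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks
\title{Optimal Logarithmic Stability for Rough Lam\'e Parameters\\
in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the optimal modulus of continuity for the recovery of both
Lam\'e parameters from the static Dirichlet-to-Neumann map on a bounded
Lipschitz domain in $\R^n$, $n\ge2$. On every bounded class of uniformly
strongly convex pairs with $\lambda\in C^r$, $r>1/2$, and $\mu\in C^s$,
$s>3/2$, a data error $\delta$ changes the parameters by at most
$C|\log\delta|^{-\min\{r,s\}}$ in $L^\infty$. Explicit real examples show
that the exponent cannot be increased. In particular, the exponent on
$C^{22}$ classes is exactly $22$.

The proof writes the difference of two elastic energies as a combination
of the two equations, acting in separate variables. A holomorphic
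extension from the null cone improves this representation step by step,
until it is accurate enough to control each frequency band of the
coefficient difference. No boundary determination and no earlier
uniqueness theorem for the inverse problem is used.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Lam\'e parameters of an isotropic body depend on its static boundary
response with a logarithmic modulus of continuity. We show that the power
of the logarithm equals the number of derivatives in the a priori bound.
The result covers shear moduli with fewer than two derivatives and first
Lam\'e parameters that are only H\"older continuous.

\subsection{The elasticity system and the inverse boundary problem}

Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. Put
\[
\varepsilon(u)=\tfrac12(\nabla u+\nabla u^T),\qquad
L_{\lambda,\mu}u=\Div\bigl(\lambda(\Div u)I+2\mu\varepsilon(u)\bigr).
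\]
For $m>0$, let $C^m(\R^n)$ be the usual space, a H\"older space when $m$ is
not an integer. The space $C^m(\overline\Omega)$ consists of restrictions
and carries the quotient norm. The class
$\mathscr C^{r,s}(\Omega;M,c_0)$ consists of the real pairs with
\begin{equation}\label{eq:class}
\mu\ge c_0,\qquad n\lambda+2\mu\ge c_0,\qquad
\|\lambda\|_{C^r(\overline\Omega)}+\|\mu\|_{C^s(\overline\Omega)}\le M,
\end{equation}
where $M,c_0>0$. The Dirichlet-to-Neumann (DN) map $\Lambda_{\lambda,\mu}$
sends the trace of a solution of $L_{\lambda,\mu}u=0$ to its traction. For
two pairs $(\lambda_j,\mu_j)$ we write $L_j,\Lambda_j$ and
\[
\delta=\|\Lambda_1-\Lambda_2\|_{H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)}.
\]
To a bounded pair $h=(h_\lambda,h_\mu)$ we attach the bilinear form
\[
\mathfrak h(u_1,u_2)=\int h_\lambda\Div u_1\Div u_2
 +2h_\mu\,\varepsilon(u_1):\varepsilon(u_2)\,dx.
\]
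If $h=\mathbf 1_\Omega(\lambda_1-\lambda_2,\mu_1-\mu_2)$ and $L_ju_j=0$ in
$\Omega$, Alessandrini's identity states that
\begin{equation}\label{eq:aless}
\langle(\Lambda_1-\Lambda_2)u_1,u_2\rangle=\mathfrak h(u_1,u_2).
\end{equation}

\subsection{Previous results and contributions}

For Calder\'on's problem, uniqueness in dimensions $n\ge3$ is due to
Sylvester and Uhlmann \cite{SU} and logarithmic stability to Alessandrini
\cite{Al}. Mandache \cite{Ma} showed that a logarithm is unavoidable, and
Novikov \cite{No} obtained exponents that grow with the smoothness of a
Schr\"odinger potential.

In three-dimensional elasticity, the results of Nakamura--Uhlmann
\cite{NU} and Eskin--Ralston \cite{ER} require a nearly constant shear
modulus. Imanuvilov and Yamamoto \cite{IY} proved global uniqueness in the
plane. Global uniqueness for smooth parameters in three dimensions was
obtained independently in \cite{O1} and \cite{DD1}. A reconstruction
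procedure followed in \cite{LLLN}, and uniqueness at a positive frequency
for $C^{16}$ parameters in \cite{DDDZ}.

The closest result is that of Diao and Durdiev \cite{DD2}. On smooth
domains in $\R^3$ and on bounded $C^{22}$ classes, they prove an
$L^\infty$ estimate by a power of $|\log\delta|^{-1}$. Their exponent is
below $1/112$ and depends on the class. (The arXiv entry of \cite{DD2} now
carries the title \emph{Sharp stability for the Lam\'e parameters in
three-dimensional isotropic elasticity}. We have had access only to the
version just described, and claim no priority for three-dimensional
statements that a revision may contain.) Here we obtain the optimal
exponent, lower the regularity to $C^{1/2+}\times C^{3/2+}$, and allow
Lipschitz domains in every dimension.

Several ingredients come from earlier work. The reduction of
Section~\ref{sec:red} is a variant of those in \cite{AITY,LNUW}.
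Holomorphic dependence on the null direction was exploited by Eskin
\cite{Es} and in \cite{O1,DD1}, and the transfer of solutions from one
medium to the other is used in \cite{O1}. Working with the two media in
separate variables is close in spirit to the mixed Green kernels of
\cite{O2} and to the complex-frequency argument of Feizmohammadi and
Krupchyk \cite{FK}. The gain from averaging over the frequency goes back
to Haberman and Tataru \cite{HT}. Extension from a characteristic variety
is the classical mechanism behind Ehrenpreis's fundamental principle; see
\cite{Ho}. The passage from a high-frequency estimate and injectivity to
stability is familiar from, for example, \cite{StU}.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $n\ge2$, $r>1/2$, $s>3/2$ and $m=\min\{r,s\}$. There is a constant
$C=C(\Omega,r,s,M,c_0)$ such that any two pairs in
$\mathscr C^{r,s}(\Omega;M,c_0)$ with $0<\delta\le1/2$ satisfy
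\begin{equation}\label{eq:main}
\|\lambda_1-\lambda_2\|_{L^\infty(\Omega)}
+\|\mu_1-\mu_2\|_{L^\infty(\Omega)}\le C|\log\delta|^{-m}.
\end{equation}
If $\delta=0$, the two pairs coincide.
\end{theorem}

The right side of \eqref{eq:main} cannot be replaced by
$o(|\log\delta|^{-m})$.

\begin{proposition}\label{prop:sharp}
Let $r>1/2$ and $s>3/2$, and suppose that a constant pair satisfies
\eqref{eq:class} strictly. Then the class contains two sequences of pairs
along which $0<\delta\to0$ and
$\|\lambda_1-\lambda_2\|_{L^\infty}\ge c|\log\delta|^{-r}$, with $c>0$. The
same holds with $\|\mu_1-\mu_2\|_{L^\infty}\ge c|\log\delta|^{-s}$.
\end{proposition}

Theorem~\ref{thm:main} follows from a linear estimate in which $h$ is
unrelated to the two media. Fix
\[
0<\gamma\le\tfrac14,\qquad \alpha=\tfrac12+\gamma,\qquad
\mathscr E=\mathscr C^{\alpha,1+\alpha}(\R^n;M,c_0).
\]
For two pairs in $\mathscr E$ and $h\in L^\infty$ supported in
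$\overline B_1$, set
\[
\delta(h)=\sup\bigl\{|\mathfrak h(u_1,u_2)|:\ L_ju_j=0\text{ in }B_2,\
\|u_j\|_{H^1(B_2)}\le1\bigr\}.
\]
Let $P_{\le k}=\phi(D/k)$, where $\phi\in C_c^\infty(B_2)$ is real, radial
and equal to one on $B_1$.

\begin{theorem}\label{thm:linear}
For every $\nu>0$ there is $C=C(\nu,n,\gamma,M,c_0)$ such that, for all
such media, all such $h$ and all $k=1,2,4,\dots$,
\[
\|P_{\le k}h\|_{L^\infty}\le\nu\|h\|_{L^\infty}+Ce^{Ck}\delta(h).
\]
\end{theorem}

\subsection{Regularity requirements}

At frequency $\tau$, the roughness of $\mu$ has size
$g=\tau^{1/2-\gamma}$ relative to a bounded first-order term. The
condition $\gamma>0$ means that $g^2\ll\tau$. It is used in the product
estimate \eqref{eq:product}, in the comparison \eqref{eq:compare}, and in
the recovery of $h_\lambda$ in Section~\ref{sec:high}. The ranges
$r\le1/2$ and $s\le3/2$ are not treated, and we do not claim that these
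thresholds are necessary. Regularity beyond that of $\mathscr E$ enters
only in the last step, and only through the difference of the
coefficients.

\subsection{Proof strategy}

Each $L_j$ is reduced to a system $\cN_j$ whose leading part is the
Laplacian. If $\delta(h)\le e^{-40\tau}\|h\|_{L^\infty}$, then up to a
negligible error the reduced form of $\mathfrak h$ has the kernel
\[
\cN_1^xA(x,y)+\cN_2^yB(x,y).
\]
The pair $(A,B)$ is not unique, and we look for one that decays like
$e^{-\tau|x-y|}$. A Carleman estimate gives such a pair with a loss
$e^{Cg}$. Sections~\ref{sec:free} and~\ref{sec:rep} remove this loss by
repeatedly restricting the symbol of $A$ to the null cone and extending it
again. In Section~\ref{sec:high}, testing against explicit solutions of
the frozen systems shows that the part of $h$ at frequency $\tau$ is
$O(\tau^{-\gamma/2}\|h\|_{L^\infty})$. Section~\ref{sec:exact} uses the
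same representation to show that $\delta(h)=0$ forces $h=0$. Compactness
then controls the bounded frequencies.

\subsection{Notation and conventions}

Pairings are complex bilinear, $\zeta^2=\zeta\cdot\zeta$, and a superscript
$t$ denotes the transpose. The parameter $\tau$ is a sufficiently large
power of two, $g=\tau^{1/2-\gamma}$, and $H^j_\tau$ is $H^j(\R^n)$ with the
norm $\|\langle D/\tau\rangle^ju\|_{L^2}$. Constants never depend on
$\tau$, on $h$ or on the choice of media in $\mathscr E$. Bounds for
differential operators between the spaces $H^j_\tau$ persist after
conjugation by $e^{\eta\cdot x}$ with $|\eta|\le8\tau$, and we use this
without comment.

\section{The reduced system and a Carleman estimate}\label{sec:red}

We choose a pressure variable for which the roughest term acts in one
direction only, from the displacement to the pressure.

\subsection{The exact reduction}

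Fix $(\lambda,\mu)\in\mathscr E$, write $L=L_{\lambda,\mu}$, and put
\[
\tm=P_{\le\tau}\mu,\qquad \ell=\lambda+2\tm,\qquad
\varkappa=\frac{\lambda+\tm}{\tm\ell},\qquad
L^\sharp u=2\Div\bigl((\mu-\tm)\varepsilon(u)\bigr).
\]
Since $\|\mu-\tm\|_{L^\infty}\lesssim\tau^{-1-\alpha}$, the functions $\tm$
and $\ell$ are bounded below, and $L^\sharp:H^1_\tau\to H^{-1}_\tau$ has
norm $O(g)$. Also $|\nabla^2\tm|\lesssim g$, and each further derivative
costs a factor $\tau$. For pairs $(u,p)$ with values in $\C^n\times\C$ we
use the spaces
\[
\cU=H^1_\tau\times L^2,\qquad \cF=H^{-1}_\tau\times H^{-2}_\tau .
\]
Define $\mathsf S:H^1_\tau\to\cU$ and $\mathsf R:H^{-1}_\tau\to\cF$ by
\[
\mathsf Su=(u,\ \ell\Div u+\nabla\tm\cdot u),\qquad
\mathsf Rf=\bigl(\tm^{-1}f,\ \tm\Div(\tm^{-1}f)\bigr).
\]
With $\vartheta=(p-\nabla\tm\cdot u)/\ell$ and
\[
\mathcal A=\tm^{-1}\bigl[\nabla((\lambda+\tm)\vartheta)-\vartheta\nabla\tm
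 +2\varepsilon(u)\nabla\tm+L^\sharp u\bigr],
\]
define operators from $\cU$ to $\cF$ by
\begin{gather*}
\cV(u,p)=\bigl(\mathcal A,\ -\nabla\tm\cdot\mathcal A-2\Div(\vartheta\nabla\tm)\bigr),\qquad
\cQ(u,p)=\bigl(0,\ \Div L^\sharp u-(\Delta\nabla\tm)\cdot u\bigr),\\
\cW=\cV+\cQ,\qquad \cN=\Delta+\cW .
\end{gather*}

\begin{lemma}\label{lem:red}
\begin{enumerate}
\item[(i)] $\mathsf RL=\cN\mathsf S$.
\item[(ii)] $\cV=\sum_i\partial_i\circ\mathsf a_i+\cV'$, where
$\|\mathsf a_i\|_{C^\alpha}\lesssim1$ and $\|\cV'\|\lesssim g$. Moreover
$\|\cQ\|\lesssim\tau g$. The displacement part of $\cV(0,p)$ is
$\nabla(\varkappa p)$ plus $p$ times a bounded vector field.
\item[(iii)] For $\bu=(v,f)\in\cF'$ put $\tilde v=\tm^{-1}(v-f\nabla\tm)$.
Then $u=\mathsf R^t\bu=\tilde v-\nabla f$, and
\begin{align}
\ell\,(\cN^t\bu)_{n+1}&=\Div(\tm\nabla f)-(\lambda+\tm)\Div u-\nabla\tm\cdot u,
\label{eq:scalar}\\
\Div u&=\mathsf D\bu-(\cN^t\bu)_{n+1},\qquad
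\mathsf D\bu:=\ell^{-1}\bigl[\tm\Div\tilde v+\nabla\tm\cdot(2\nabla f-\tilde v)\bigr].
\label{eq:div}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
If $(u,p)=\mathsf Su$, then $\vartheta=\Div u$, and expanding $Lu$ gives
$\tm^{-1}Lu=\Delta u+\mathcal A$. Next,
\[
\Div(L-L^\sharp)u=\Delta(\ell\vartheta)-2\Div(\vartheta\nabla\tm)
 +2\sum_j\Div(\partial_j\tm\,\nabla u_j).
\]
By the identity $2\Div(a\nabla b)=\Delta(ab)+a\Delta b-b\Delta a$, this equals
\[
\Delta p+\nabla\tm\cdot\Delta u-(\Delta\nabla\tm)\cdot u-2\Div(\vartheta\nabla\tm).
\]
Adding $\Div L^\sharp u$ and subtracting
$\nabla\tm\cdot(\Delta u+\mathcal A)$ proves (i). For (ii), move the
derivatives to the left. This differentiates only $\tm$ and $\nabla\tm$,
and the resulting terms, together with those containing $L^\sharp$, have
norm $O(g)$. Pairing $\cN(0,p)$ with $\bu$ gives
\[
(\cN^t\bu)_{n+1}=\Delta f+\ell^{-1}\bigl[-(\lambda+\tm)\Div\tilde v
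 +\nabla\tm\cdot(2\nabla f-\tilde v)\bigr],
\]
and substituting $\tilde v=u+\nabla f$ proves (iii).
\end{proof}

\subsection{A Carleman estimate with subexponential loss}

\begin{lemma}\label{lem:carleman}
If $\tau\le|\eta|\le8\tau$ and $U\in\cU$ is supported in $B_3$, then
$\|e^{\eta\cdot x}U\|_\cU\le e^{Cg}\|e^{\eta\cdot x}\cN U\|_\cF$.
\end{lemma}

\begin{proof}
Let $\varphi=\eta\cdot x+\kappa|x|^2$, where $|\eta|\sim\tau$ and
$1\le\kappa\le\tau^{1/2}$, and let
$\Delta_\varphi=e^\varphi\Delta e^{-\varphi}$. The commutator of the
symmetric and antisymmetric parts of $\Delta_\varphi$ gives
\[
\|\Delta_\varphi a\|_{L^2}^2\ge
8\kappa\bigl(\|\nabla a\|_{L^2}^2+\|a\nabla\varphi\|_{L^2}^2\bigr).
\]
Hence, for $a$ supported in a fixed ball and $j=0$,
\begin{equation}\label{eq:carl}
\tau\sqrt\kappa\,\|a\|_{H^{j+2}_\tau}\lesssim\|\Delta_\varphi a\|_{H^j_\tau};
\end{equation}
the second derivatives are estimated from the equation. As in \cite{ST},
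the cases $j=-1,-2$ follow by applying this to a cutoff of
$\langle D/\tau\rangle^ja$. The cutoff error is $O(\tau^{-\infty})$ and the
commutator has size $O(\kappa)\ll\tau\sqrt\kappa$.

Write $e^\varphi U=(u,p)$ and $e^\varphi\cN U=(f_1,f_2)$. By
Lemma~\ref{lem:red}(ii), in the norms of $\cU$ and $\cF$,
\[
\tau\sqrt\kappa\|u\|\lesssim\|f_1\|+\tau\|u\|+\tau\|p\|,\qquad
\tau\sqrt\kappa\|p\|\lesssim\|f_2\|+\tau\|p\|+\tau g\|u\|.
\]
Multiply the first inequality by $\sqrt g$, add, and take for $\kappa$ a
large multiple of $g$.
\end{proof}

\section{Kernels and the constant-coefficient equation}\label{sec:free}

This section concerns the equation $\Delta_xA+\Delta_yB=G$. We replace a
given solution by one that is controlled by $G$ and by the symbol of $A$
on the null cone.

\subsection{Norms and symbols}

A \emph{kernel} is a distribution $X(x,y)$ with values in
$\C^{n+1}\otimes\C^{n+1}$. We write $w=y-x$. To measure $X$ in type
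$(\mathcal X,\mathcal Y)$ is to regard it as an operator
$\mathcal Y'\to\mathcal X$. The letters $Z$, $A$, $B$ always have the types
$(\cU,\cU)$, $(\cU,\cF)$, $(\cF,\cU)$, and $F,G$ have the type $(\cF,\cF)$.
Let $|X|_\infty$ be the operator norm, and let
\[
|X|_2=\inf\bigl\{\|X'\|_{\rm HS}+\tau^{n/2}|\langle x\rangle^nX''|_\infty:\
X=X'+X''\bigr\},
\]
where HS denotes the Hilbert--Schmidt norm. If $X$ is supported in
$x\in B_3$, then
\begin{equation}\label{eq:equiv}
|X|_\infty\lesssim|X|_2\lesssim\tau^{n/2}|X|_\infty .
\end{equation}
Both norms are submultiplicative under the differential operators and
convolutions used below, and under all bounded operators in $y$.

Fix $q\in\{2,\infty\}$, a vector $\eta_*$ with $\tau\le|\eta_*|\le7\tau$,
and $4\le J\le\tau$. Put
\[
\sigma=\tau/J,\qquad E=B(\eta_*,\sigma),\qquad
|X|=\sup_{\eta\in E}|e^{\eta\cdot w}X|_q .
\]
The letter $\Theta$ stands for $1$ when $q=2$. When $q=\infty$ it stands
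for a power $J^{C(n)}$, which may change from line to line. We write
$\preceq$ for an estimate $\lesssim$ whose left side is measured on
$B(\eta_*,c\sigma)$, for some fixed $c>0$. Finitely many such estimates
can be composed. If $\chi,\chi'$ are bump functions at scale $1/\tau$ about
$x_0$ and $x_0+w_0$, optimizing over $\eta\in E$ gives
\begin{equation}\label{eq:cubes}
|\chi(x)\chi'(y)X|_\infty\lesssim e^{-\eta_*\cdot w_0-\sigma|w_0|}\,|X|.
\end{equation}

The \emph{symbol}
\[
\widehat X(x,\zeta)=\int X(x,x+w)e^{\zeta\cdot w}\,dw
\]
is holomorphic in the tube $\cD=E+i\R^n$. On symbols, $\Delta_y$ acts as
$\zeta^2$ and $\Delta_x$ acts as $\zeta^2+\mathsf b$, where
\[
\mathsf b=\Delta+2\zeta\cdot\nabla .
\]
The \emph{spectrum} of $X$ is the $x$-frequency support of its symbol. The
operator $P_{\le k}$ acts on kernels by averaging the translates
$X(x+z,y+z)$, and thus on symbols in the variable $x$. On a differential
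operator it acts by truncating the coefficients.

Let $\Sigma=\{\zeta\in\cD:\zeta^2=0\}$. There $|\zeta|\sim\tau$. Define
\[
[X]=\max_{|\beta|\le2}\tau^{-|\beta|}
\begin{cases}
\bigl(\sigma^{2-n}\int_\Sigma\|\partial_x^\beta\widehat X(\cdot,\zeta)\|_{L^2}^2\,dS\bigr)^{1/2},&q=2,\\[2pt]
\sup_{\R^n\times\Sigma}|\partial_x^\beta\widehat X|,&q=\infty.
\end{cases}
\]
Let $\pi^x$ be convolution in $x$ with a radial mollifier supported in
$|x|\le1/\tau$. By the mean value property, $1-\pi^x=\Delta_x\mathsf E^x$,
where $\mathsf E^x$ is a convolution with the same support and has norm
$O(\tau^{-2})$ from $\cF$ to $\cU$. Define $\pi^y,\mathsf E^y$ likewise, and
put $\pi=\pi^x\pi^y$.

\subsection{Division and restriction}

\begin{lemma}\label{lem:division}
If $\widehat X=0$ on $\Sigma$, then $X=\Delta_yY$ for a unique kernel $Y$,
and $|Y|\preceq(\tau\sigma)^{-1}|X|$. Here $Y$ is measured with two more
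derivatives in $y$ than $X$.
\end{lemma}

\begin{proof}
Necessarily $\widehat Y=\widehat X/\zeta^2$, which is holomorphic. Put
$e=\eta_*/|\eta_*|$. The roots of $z\mapsto(\zeta+ze)^2$ have sum
$-2\zeta\cdot e$, so one of them has modulus at least $\tau/2$. Therefore
\begin{equation}\label{eq:circle}
|(\zeta+ze)^2|\gtrsim\tau\sigma\langle\zeta/\tau\rangle^2
\end{equation}
on at least one of the circles $|z|=\sigma/4$, $|z|=\sigma/2$. Apply the
mean value formula on that circle. It expresses $e^{\eta\cdot w}Y$ as an
average of the kernels $e^{(\eta+ze)\cdot w}X$, composed with Fourier
multipliers in $y$ that are bounded by
$C(\tau\sigma)^{-1}\langle D/\tau\rangle^{-2}$.
\end{proof}

\begin{lemma}\label{lem:restrict}
\begin{enumerate}
\item[(i)] One has $[\pi X]\lesssim[X]$ and $[\pi X]\preceq\Theta|X|$. If $X$
has spectrum in $|\xi|\le4\tau$, then $[X]\preceq\Theta|X|$; for
$q=\infty$ this bound holds for $|\widehat X|$ at all points of the smaller
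tube with $|\zeta|\le20\tau$.
\item[(ii)] If $\Delta_xA+\Delta_yB=G$ and the spectrum of $A$ lies in
$|\xi|\ge k/2$, then
\[
[\pi A]\preceq\Theta(\sigma k)^{-1}|G|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\Sigma$, the operator $\pi^y$ acts as the identity and $\pi^x$ acts
as convolution with a function of bounded $L^1$ norm. This is the first
claim. In the other two cases, the relevant values of the symbol are
Fourier transforms in $w$ of $e^{\eta\cdot w}X$, convolved in both
variables with Schwartz functions at scale $1/\tau$. Such a convolution has
Hilbert--Schmidt norm $\lesssim|X|$ when $q=2$. By \eqref{eq:cubes}, it is
pointwise $\preceq\tau^n\langle\sigma w\rangle^{-n-1}|X|$ when $q=\infty$,
which settles that case. For $q=2$, Plancherel's theorem bounds the squared
$L^2$ norm of the symbol over $\cD\cap\{|\zeta|\le20\tau\}$ by
$C\sigma^n|X|^2$. The sub-mean value inequality on balls of radius
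$c\sigma$ passes to $\Sigma$ at the cost of a factor $\sigma^{-2}$.

(ii) On $\Sigma$ we have $\mathsf b\,\widehat{\pi A}=\widehat{\pi G}$, and
$\mathsf b$ is the multiplier $b(\xi,\zeta)=-|\xi|^2+2i\zeta\cdot\xi$. Fix
$\zeta_0\in\Sigma$ and $\xi\ne0$. The tangent space of $\Sigma$ at
$\zeta_0$ contains $\zeta_0$ and all real vectors orthogonal to
$\Re\zeta_0$ and $\Im\zeta_0$. It therefore contains a unit vector
$\mathsf t$ with $|\mathsf t\cdot\xi|\ge|\xi|/2$. On a holomorphic disk
$\zeta(z)=\zeta_0+z\mathsf t+O(|z|^2/\tau)$ in $\Sigma$,
\[
b(\xi,\zeta(z))=b(\xi,\zeta_0)+2iz\,\mathsf t\cdot\xi+O(|\xi||z|^2/\tau).
\]
Thus $|b|\gtrsim\sigma|\xi|$ on one of the circles $|z|=c\sigma$,
$|z|=2c\sigma$. The Fourier transform of $\widehat{\pi A}$ at
$(\xi,\zeta_0)$ is the mean, over that circle, of the Fourier transform of
$\widehat{\pi G}$ divided by $b$. For $q=2$, bound the latter transform by
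its $L^2$ mean over $B(\zeta_0,4c\sigma)$ and integrate as in (i).

For $q=\infty$, decompose into dyadic annuli $|\xi|\sim l\gtrsim k$. If
$l\gg\tau$, then $|b|\gtrsim l^2$. Otherwise divide the annulus into
$O(J^n)$ cubes of side $c'l/J$; one circle serves for all $\xi$ in a cube.
In both cases the smoothly localized multiplier $1/b$ has a kernel of $L^1$
norm $O((\sigma l)^{-1})$. Summation completes the proof.
\end{proof}

\subsection{Extension from the null cone}

Put $\varrho(\zeta)=1+|\zeta^2|/(\tau\sigma)$. This weight dominates
$\langle\zeta/\tau\rangle$ and satisfies
\begin{equation}\label{eq:temperate}
\varrho(\zeta)\lesssim\varrho(\zeta')\langle(\zeta-\zeta')/\sigma\rangle^2
\qquad(\zeta,\zeta'\in\cD).
\end{equation}

\begin{lemma}\label{lem:extension}
There is a linear operator $\mathsf X$ that extends square integrable
holomorphic functions from $\Sigma$ to $\cD'=B(\eta_*,c\sigma)+i\R^n$, with
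\[
\int_{\cD'}\varrho^N\Bigl(|\mathsf Xa|^2
 +\sigma^{-2}\sum_j|\zeta_j\mathsf Xa-\mathsf X(\zeta_ja)|^2\Bigr)
\le C_N\sigma^2\int_\Sigma|a|^2\,dS\qquad\text{for every }N.
\]
\end{lemma}

\begin{proof}
Where $|\zeta^2|\le c\tau\sigma$, let $\varpi(\zeta)=\zeta+ze\in\Sigma$, with
$z$ the small root from the proof of Lemma~\ref{lem:division}. This is a
holomorphic retraction, and
$\int|a\circ\varpi|^2\lesssim\sigma^2\int_\Sigma|a|^2$. Let $\chi$ be a
cutoff to this region, equal to one near $\Sigma$, with
$|\bar\partial\chi|\lesssim1/\sigma$. H\"ormander's theorem
\cite[Lemma~4.4.1]{Ho} states that on a pseudoconvex domain, if the Levi
form of $\varphi$ is at least $c_1>0$, then a closed $(0,1)$-form $f$ equals
$\bar\partial u$ with
$\int|u|^2e^{-\varphi}\le2c_1^{-1}\int|f|^2e^{-\varphi}$. Apply it on $\cD'$
with $\varphi=|\Re\zeta-\eta_*|^2/\sigma^2$ and
$f=(a\circ\varpi)\,\bar\partial\chi/\zeta^2$, and take the minimal solution.
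Then $\mathsf X_0a=\chi\,(a\circ\varpi)-\zeta^2u$ is a holomorphic extension,
linear in $a$, and
\[
\int_{\cD'}\varrho^{-2}|\mathsf X_0a|^2\lesssim\sigma^2\int_\Sigma|a|^2\,dS .
\]
To localize it, put
$\Gamma_\xi(\zeta)=\exp\bigl((\zeta-\eta_*-i\xi)^2/\sigma^2\bigr)$. Then
$|\Gamma_\xi|\lesssim e^{-|\Im\zeta-\xi|^2/\sigma^2}$ and
$\int\Gamma_\xi^2\,d\xi=c_n\sigma^n$. Hence
\[
\mathsf Xa=(c_n\sigma^n)^{-1}\int\Gamma_\xi\,\mathsf X_0(\Gamma_\xi a)\,d\xi
\]
extends $a$. Apply the Cauchy--Schwarz inequality in $\xi$. By
\eqref{eq:temperate}, the first Gaussian moves any power of $\varrho$ from
$\zeta$ to $\eta_*+i\xi$, and the second moves it to $\Sigma$, where
$\varrho=1$. This bounds $\mathsf Xa$. In the commutator, $\zeta_j$ may be
replaced by $(\zeta-\eta_*-i\xi)_j$, which costs $O(\sigma)$ next to either
Gaussian.
\end{proof}

\begin{proposition}\label{prop:free}
There is a linear map $(A,B)\mapsto Z$ that commutes with every
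$P_{\le k}$, enlarges $x$-supports by at most $1/\tau$, and satisfies
\begin{align}
|Z|&\preceq\Theta(\tau\sigma)^{-1}|(A,B)|,\label{eq:free1}\\
|(A-\Delta_yZ,\ B+\Delta_xZ)|&\preceq
\Theta\bigl([\pi A]+(\tau\sigma)^{-1}|G|\bigr),\qquad
G=\Delta_xA+\Delta_yB.\label{eq:free2}
\end{align}
\end{proposition}

\begin{proof}
Put $Z_0=\pi^x\mathsf E^yA-\mathsf E^xB$. Then
\[
A-\Delta_yZ_0=\pi A+\mathsf E^xG,\qquad
B+\Delta_xZ_0=\pi B+\pi^x\mathsf E^yG,
\]
and the terms containing $G$ are $O(\tau^{-2}|G|)$. Define $A'$ by
$\widehat{A'}(x,\cdot)=\mathsf X\bigl(\widehat{\pi A}(x,\cdot)|_\Sigma\bigr)$.
Lemma~\ref{lem:extension} gives $|A'|\preceq\Theta[\pi A]$, in any of the
four types. For $q=2$ this follows from the sub-mean value inequality and
Plancherel's theorem. For $q=\infty$, Fourier inversion bounds the kernel
pointwise, with exponential decay, and Schur's test applies.

By Lemma~\ref{lem:division}, $\pi A-A'=\Delta_yZ_1$, and $Z=Z_0+Z_1$
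satisfies \eqref{eq:free1}. It remains to estimate $B'=\pi B+\Delta_xZ_1$.
Since $\Delta_xA'+\Delta_yB'=\pi G$, and
$\mathsf b\,\widehat{\pi A}=\widehat{\pi G}$ on $\Sigma$,
\[
\zeta^2(\widehat{A'}+\widehat{B'})=\widehat{\pi G}-\mathsf b\widehat{A'}
=\widehat{\pi G}-\mathsf X\widehat{\pi G}
 -2\sum_j(\zeta_j\mathsf X-\mathsf X\zeta_j)\,\partial_j\widehat{\pi A}.
\]
The right side is the symbol of a kernel of norm
$\preceq\Theta(|G|+\sigma\tau[\pi A])$. Another application of
Lemma~\ref{lem:division} proves \eqref{eq:free2}.
\end{proof}

\section{Localized representations of the energy difference}\label{sec:rep}

Fix two media in $\mathscr E$, and suppose that
\begin{equation}\label{eq:norm}
\|h\|_{L^\infty}\le1,\qquad \delta(h)\le e^{-40\tau}.
\end{equation}
Operators of the first medium act in $x$, and those of the second act in
$y$. A \emph{representation} of $F$ is a pair $(A,B)$, supported in
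$x\in B_3$, with $\cN_1A+\cN_2B=F$. This equation is preserved by the change
\[
(A,B)^Z=(A^Z,B^Z)=(A-\cN_2Z,\ B+\cN_1Z).
\]

\subsection{Graded norms}

Given a power of two $k_0<\tau$, define the frequency blocks
\[
P_{k_0}=P_{\le k_0},\qquad P_k=P_{\le k}-P_{\le k/2}\quad(k_0<k<\tau),\qquad
P_\tau=1-P_{\le\tau/2},
\]
where $k$ is dyadic. The \emph{degree} $d\in\{0,1,2\}$ of an entry of a
kernel is the number of its indices equal to $n+1$. Let $X^{(d)}$ be the
part of degree $d$. For $\omega\ge1$ set
\[
\gn X_a=\max_{d,k}\ \omega^{-d}(k/k_0)^{a-d}\,|P_kX^{(d)}|.
\]
Then $\gn X_{3/2}\le(\tau/k_0)\gn X_{1/2}$.

By Lemma~\ref{lem:red}(ii), $\|\cV\|\lesssim\tau$ and
$\|P_k\cV\|\lesssim\tau k^{-\alpha}$ for $k>k_0$. We also have
$\|P_k\cQ\|\lesssim\tau^{1-\gamma}k^{1/2}$, because
$|P_k\Delta\nabla\tm|\lesssim k^{3/2-\gamma}$ and $\Div L^\sharp$ has
spectrum in $|\xi|\ge\tau$. Spectra add under products. Hence, in either
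variable,
\begin{equation}\label{eq:blocks}
\begin{gathered}
|P_k(\cV P_lX)|\lesssim\tau|P_lX|\cdot
\begin{cases}1,&k/16\le l\le16k,\\ \max(k,l)^{-\alpha},&\text{otherwise},\end{cases}\\
|P_k(\cQ P_lX)|\lesssim\tau^{1-\gamma}\max(k,l)^{1/2}|P_lX|.
\end{gathered}
\end{equation}
The operator $\cV$ changes the degree by at most one. The operator $\cQ$
raises it by one, so it acts only on degrees $0$ and $1$. Summing
\eqref{eq:blocks} over $l$, and using $\alpha>1/2$, we obtain
\begin{equation}\label{eq:product}
\gn{\cV X}_{1/2}\lesssim\tau\omega\,\gn X_{3/2},\qquad
\gn{\cQ X}_{1/2}\lesssim\omega^{-1}\tau^{1-\gamma}k_0^{1/2}\log\tau\,\gn X_{3/2}.
\end{equation}

\subsection{The source term}

Let $H$ be the kernel of the form
$\mathfrak h(\mathsf R_1^t\bu_1,\mathsf R_2^t\bu_2)$. Write
$\mathsf r(u)=\frac12(\nabla u-\nabla u^T)$ and
\[
\mathcal J(u,u')=\sum_{i,j}\partial_iu_j\,\partial_ju_i'-\Div u\Div u'.
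\]
Then $\varepsilon(u):\varepsilon(u')
=\mathsf r(u):\mathsf r(u')+\Div u\Div u'+\mathcal J(u,u')$. With
$u_j=\mathsf R_j^t\bu_j$, let $F_0$ be the kernel of
\begin{equation}\label{eq:F0}
\int(h_\lambda+2h_\mu)\,\mathsf D_1\bu_1\,\mathsf D_2\bu_2
 +2h_\mu\,\mathsf r(\tilde v_1):\mathsf r(\tilde v_2)
 +2h_\mu\,\mathcal J(u_1,u_2)\,dx.
\end{equation}
By \eqref{eq:div},
\begin{equation}\label{eq:HF}
H=F_0+\cN_1A_0+\cN_2B_0,
\end{equation}
where $A_0,B_0$ are supported on the diagonal over $\overline B_1$, and only
the last row of $A_0$ is nonzero.

\begin{lemma}\label{lem:source}
There is a kernel $F$, with a representation supported in
$\overline B_2\times\overline B_2$, such that
$|e^{\eta\cdot w}(F-F_0)|_\infty\le1$ for $|\eta|\le8\tau$. If
$\delta(h)=0$, then $F=F_0$. For $q=\infty$,
\begin{equation}\label{eq:source}
\gn F_{1/2}\lesssim\tau^{5/2}k_0^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
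Let $\mathcal G_j$ be the Dirichlet inverse of $L_j$ on $B_2$, and let
$\Pi_j=1-\mathcal G_jL_j$. Then
\[
\mathfrak h(u_1,u_2)=\mathfrak h(\mathcal G_1L_1u_1,u_2)
 +\mathfrak h(\Pi_1u_1,\mathcal G_2L_2u_2)+\mathfrak h(\Pi_1u_1,\Pi_2u_2).
\]
So the kernel of $\mathfrak h$ is $L_1a+L_2b+e$, where $a,b,e$ are supported
in $\overline B_2\times\overline B_2$ and $e$ has norm $O(\delta(h))$ on
$H^1\times H^1$. By Lemma~\ref{lem:red}(i), the kernel
$F=F_0-\mathsf R_1\mathsf R_2e$ has the representation
$(\mathsf S_1\mathsf R_2a-A_0,\ \mathsf R_1\mathsf S_2b-B_0)$. The bound for
$F-F_0$ follows from \eqref{eq:norm}.

The first two terms of \eqref{eq:F0}, and the one containing
$\mathcal J(\tilde v_1,\tilde v_2)$, have norm $O(\tau^2)$. For the others
we use
\begin{gather*}
\mathcal J(u,u')=\Div\bigl((u\cdot\nabla)u'-u\Div u'\bigr),\\
\mathcal J(\nabla f,\nabla f')=\Delta(\nabla f\cdot\nabla f')
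 -\sum_{i,j}\partial_i\partial_j(\partial_if\,\partial_jf').
\end{gather*}
By the first identity, the form $\int(P_lh_\mu)\mathcal J$ has norm
$O(\tau l)$ on $H^1_\tau\times H^1_\tau$. The $l$th block of the map
$\bu\mapsto\tilde v$ is $O(l^{-\alpha})$ for $l>k_0$. The terms with
$\mathcal J(\nabla f_1,\tilde v_2)$ and $\mathcal J(\tilde v_1,\nabla f_2)$
have degree at least one, and their $k$th blocks are therefore
\[
\lesssim\tau^2\Bigl(k+\sum_{l\le\tau}l^{1-\alpha}\Bigr)\lesssim\tau^{5/2}k^{1/2}.
\]
By the second identity, the remaining term, of degree two, has $k$th block
$O(\tau^2k^2)$. Thus $|P_kF_0^{(d)}|\lesssim\tau^{5/2}k^{d-1/2}$, which gives
\eqref{eq:source}.
\end{proof}

\subsection{Improvement for a small ball of weights}

Fix a small $\epsilon=\epsilon(n,\gamma)<\gamma/2$ such that
$(1/2-\gamma)/\epsilon$ is an integer. We use two sets of parameters:
\[
\begin{array}{llllll}
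\text{(a)}& q=2,&\tau^\epsilon\le\kappa\le g\tau^{-\epsilon},&
J=\kappa\tau^\epsilon,& k_0\sim J^2,&\omega=(\kappa\tau^{-\epsilon})^{1/2};\\[2pt]
\text{(b)}& q=\infty,&\kappa=0,&4\le J\le\tau^\epsilon,&
k_0\sim\tau^{\gamma/3},&\omega=1.
\end{array}
\]
In both cases \eqref{eq:product} gives
$\gn{\cW X}_{1/2}\lesssim\tau\omega\gn X_{3/2}$.

\begin{proposition}\label{prop:local}
Let $(A,B)$ represent $F$, and in case \textup{(a)} or \textup{(b)} put
\[
\sN=\gn{e^{\kappa|x|^2}(A,B)}_{3/2},\qquad \sF=\gn{e^{\kappa|x|^2}F}_{1/2}.
\]
For every $N$ there is a kernel $Z$, whose $x$-support lies within
$C_N/\tau$ of that of $(A,B)$, such that
\[
\gn{e^{\kappa|x|^2}(A,B)^Z}_{3/2}\preceq\tau^{-N}\sN+\Theta\sF/\tau,\qquad
\gn{e^{\kappa|x|^2}Z}_{3/2}\preceq\sN+\sF .
\]
\end{proposition}

\begin{proof}
It is enough to obtain the factor $\tau^{-\epsilon/2}$ in place of
$\tau^{-N}$, and then to iterate finitely many times.

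\emph{Step 1: reduction to the lowest block.}
Multiply all kernels by $e^{\kappa|x|^2}$. This replaces $\nabla_x$ by
$\nabla_x-2\kappa x$. Since $x$ may be cut off outside $B_3$ and
$\kappa\le\tau^{1/2}$, the new $\cW_1$ still satisfies \eqref{eq:blocks}.
The operator $\Delta_x$ becomes $\Delta_x+\cK$, where
\[
\cK=-4\kappa x\cdot\nabla_x+4\kappa^2|x|^2-2n\kappa,\qquad
\gn{\cK X}_{1/2}\lesssim\kappa\tau\gn X_{3/2}
\]
for kernels supported in $x\in B_3$. Thus
$G=\Delta_xA+\Delta_yB=F-(\cW_1+\cK)A-\cW_2B$ satisfies
$\gn G_{1/2}\lesssim\sF+\tau(\omega+\kappa)\sN$.

Take $Z$ from Proposition~\ref{prop:free}, so that
$\gn Z_{3/2}\preceq\Theta(\tau\sigma)^{-1}\sN$. The pair $(A,B)^Z$ differs
from the pair in \eqref{eq:free2} by $(-\cW_2Z,(\cW_1+\cK)Z)$. The norm
$\gn\cdot_{3/2}$ of this difference is
\[
\preceq\frac\tau{k_0}\,\tau(\omega+\kappa)\,\frac{\Theta}{\tau\sigma}\,\sN
=\frac{\Theta J(\omega+\kappa)}{k_0}\,\sN .
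\]
Apply \eqref{eq:free2} to each block, and Lemma~\ref{lem:restrict}(ii) to
the blocks with $k>k_0$. With $a=P_{k_0}A$, we obtain
\begin{equation}\label{eq:step}
\gn{(A,B)^Z}_{3/2}\preceq\Theta\Bigl(\frac{J(\omega+\kappa)}{k_0}\,\sN
 +\frac\sF\tau+\max_d\omega^{-d}[a^{(d)}]\Bigr).
\end{equation}
In both cases $\Theta J(\omega+\kappa)/k_0\lesssim\tau^{-\epsilon}$, provided
that $\epsilon$ is small. It remains to bound $[a]$. Derivatives of
$\widehat a$ are controlled by Bernstein's inequality. Outside $B_4$, the
symbol $\widehat a$ and its derivatives are $O(\tau^{-\infty}\sN)$, so we
may cut it off in $x$.

\emph{Step 2: case \textup{(a)}.}
The equation gives
\[
(\Delta_x+\cK)a+\Delta_yP_{k_0}B
=P_{k_0}(F-\cW_1A-\cW_2B)+(\cK P_{k_0}-P_{k_0}\cK)A .
\]
Since $\cK$ has polynomial coefficients, the commutator has spectrum in
$|\xi|\le2k_0$ and graded norm $O(\kappa\tau\sN/k_0)=O(\tau\sN)$. On
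$\Sigma$, the left side has the symbol
$(\nabla+\zeta-2\kappa x)^2\widehat a$. Apply \eqref{eq:carl} with $j=0$ for
each $\zeta\in\Sigma$, integrate, and use Lemma~\ref{lem:restrict}(i):
\[
\omega^{-d}[a^{(d)}]\preceq\frac{\sF+\tau\omega\sN}{\tau\sqrt\kappa}
\le\frac\sF\tau+\tau^{-\epsilon/2}\sN .
\]

\emph{Step 3: case \textup{(b)}.}
Put $b=P_{k_0}B$. Let $\cV_j^\flat=\sum_i\partial_i\circ\mathsf a^\flat_{j,i}$,
where the coefficients of Lemma~\ref{lem:red}(ii) are truncated at
frequency $k_0^{1/2}$. We claim that
\[
\bigl|\Delta_xa+\Delta_yb+\cV_1^\flat a+\cV_2^\flat b\bigr|
\lesssim\mathsf e:=\sF+\tau k_0^{-1/4}\sN .
\]
Indeed, $\cQ$ contributes $\tau^{1-\gamma}k_0^{1/2}\log\tau\,\sN$, and $\cV'$
contributes $g(\tau/k_0)^{1/2}\sN$. The discarded part of the coefficients
contributes $\tau k_0^{-\alpha/2}\sN$, by the argument for
\eqref{eq:blocks}. Commuting $P_{k_0}$ with $\cV_j^\flat$ costs
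$\tau k_0^{-1/2}\sN$.

Pass to symbols by Lemma~\ref{lem:restrict}(i). We may discard
$\Delta\widehat a$ and the $x$-derivative in the symbol of $\cV_1^\flat a$.
By \eqref{eq:cubes}, we may also replace $\mathsf a_{2,i}^\flat(y)$ by
$\mathsf a_{2,i}^\flat(x)$. These changes cost $O(\Theta k_0^2\sN)$. With
$\mathsf m_j=\sum_i\zeta_i\mathsf a^\flat_{j,i}(x)=O(\tau)$, acting on the
$j$th index, we get
\begin{equation}\label{eq:transport}
\zeta^2(\widehat a+\widehat b)+2\zeta\cdot\nabla\widehat a
 +\mathsf m_1\widehat a-\mathsf m_2\widehat b=O(\Theta\mathsf e),
\qquad|\zeta|\le20\tau .
\end{equation}
In particular $\zeta^2(\widehat a+\widehat b)=O(\Theta(\sF+\tau k_0\sN))$.
The mean value formula on the circles \eqref{eq:circle} then gives
$\tau(\widehat a+\widehat b)=O(\Theta\mathsf e)$ on $\Sigma$. Hence
\eqref{eq:transport} implies
\[
|\zeta\cdot\nabla\widehat a|\lesssim\tau|\widehat a|+\Theta\mathsf e
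\qquad\text{on }\Sigma .
\]
On each plane parallel to $\Re\zeta$ and $\Im\zeta$, the operator
$\zeta\cdot\nabla$ equals $2|\Re\zeta|\bar\partial$. A vector function
$\psi$ supported in a fixed disk with
$|\bar\partial\psi|\le C|\psi|+\mathsf e'$ satisfies
$|\psi|\lesssim\mathsf e'$. To see this, first bound its $L^2$ norm by the
Carleman inequality
$\sqrt{\kappa'}\|e^{\kappa'|z|^2}\psi\|_{L^2}
\lesssim\|e^{\kappa'|z|^2}\bar\partial\psi\|_{L^2}$ with a large fixed
$\kappa'$, and then apply the Cauchy transform twice. Consequently
$[a]\preceq\Theta(\sF/\tau+k_0^{-1/4}\sN)$. For small $\epsilon$ we have
$\Theta k_0^{-1/4}\le\tau^{-\epsilon}$, and \eqref{eq:step} completes the
proof.
\end{proof}

\subsection{Gluing over a sphere of weights}

From now on we write $|X|_\eta=|e^{\eta\cdot w}X|_\infty$ and
$|X|_{\le t}=\sup_{|\eta|\le t}|X|_\eta$. Let $\tau\le t\le7\tau$ and
$1\le\rho\le\tau/6$. Let $\{\eta_i\}_{i\ge1}$ be a maximal $\rho$-separated
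subset of the sphere $|\eta|=t$. Call $i$ and $j$ \emph{neighbors} if
$|\eta_i-\eta_j|\le4\rho$.

\begin{lemma}\label{lem:glue}
Suppose that $|(A,B)^{Z_i}|_{\eta_i}+\tau^2|Z_i-Z_j|_{\eta_i}\le\mathsf K$
for all neighbors $i,j$. Then there is a kernel $Z$ with
\[
|(A,B)^Z|_{\le t-6\rho}\lesssim(\tau/\rho)^{C(n)}\mathsf K .
\]
The same holds with the factor $e^{\kappa|x|^2}$ in all norms. The bound for
a given row of $A^Z$ uses only that row of $A^{Z_i}$ and of $Z_i-Z_j$.
\end{lemma}

\begin{proof}
Choose a partition of unity $\{\theta_i(w)\}_{i\ge0}$ as follows. The
function $\theta_0$ is a bump supported in $|w|\le2/\tau$ and equal to one
for $|w|\le1/\tau$. For $i\ge1$, $\theta_i$ is $1-\theta_0$ times an angular
cutoff to $|tw/|w|-\eta_i|\le2\rho$. Put $Z_0=Z_1$ and
$Z=\sum_i\theta_iZ_i$. Then
\[
A^Z=\sum_i\theta_iA^{Z_i}-\sum_{i,j}\theta_i\,\cN_2\bigl(\theta_j(Z_j-Z_i)\bigr),
\]
and there is a similar formula for $B^Z$.

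Multiplication by $\psi(w)$ has norm
$\lesssim\int\langle\xi/\tau\rangle^4|\widehat\psi(\xi)|\,d\xi$, because
$e^{i\xi\cdot w}$ is a function of $x$ times a function of $y$. Let $\eta'$
be a positive multiple of $\eta_i$, with $|\eta|+3\rho\le|\eta'|\le t$.
Then $\theta_ie^{(\eta-\eta')\cdot w}$ decays like $e^{-\rho|w|}$, so
\[
|\theta_iX|_\eta\lesssim(\tau/\rho)^{C(n)}|X|_{\eta'} .
\]
Since $\cN_2$ is local, only terms with overlapping supports occur in the
double sum. If $i,j\ge1$, they are neighbors, and we apply the last bound
twice, together with $\|\cN_2\|\lesssim\tau^2$. The other terms are
supported in $|w|\le2/\tau$. There all the weights are equivalent, and we
join the two indices by a chain of neighbors.
\end{proof}

\subsection{Removal of the exponential loss}

\begin{proposition}\label{prop:global}
Assume \eqref{eq:norm}, and put $\sN=\tau^{(3+\gamma)/2}$. The kernel $F$ of
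Lemma~\ref{lem:source} has representations of the following two kinds.
\begin{enumerate}
\item[(i)] For each $\eta_*$ with $\tau\le|\eta_*|\le4\tau$, one with
$\gn{(A,B)}_{3/2}\lesssim\sN$ on $B(\eta_*,c\tau)$, in the norm of case
\textup{(b)}.
\item[(ii)] One with $|(A,B)|_{\le\tau}\le\tau^C$, in which the first $n$
rows of $A$ satisfy $|A|_{\le\tau}\lesssim\sN$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a bound $e^{Cg}$.}
Start from the representation in Lemma~\ref{lem:source}. For $|\eta|=7\tau$,
Lemma~\ref{lem:carleman} provides a left inverse $\mathcal G_\eta$ of
$\cN_2$ on fields supported in $\overline B_2$. It takes values in such
fields and has norm at most $e^{Cg}$ for the weight $e^{\eta\cdot y}$. Let
$Z_\eta=\mathcal G_\eta A$, with $\mathcal G_\eta$ acting in $y$. Then
\[
B^{Z_\eta}=\mathcal G_\eta F,\qquad
\cN_1A^{Z_\eta}=F-\cN_2B^{Z_\eta},\qquad
\cN_1(Z_\eta-Z_{\eta'})=B^{Z_\eta}-B^{Z_{\eta'}}.
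\]
Apply Lemma~\ref{lem:carleman} in $x$. All supports are bounded, so weights
with $|\eta-\eta'|\le4$ are equivalent. Lemma~\ref{lem:glue}, with $\rho=1$,
gives a representation with $|(A,B)|_{\le6\tau}\le e^{Cg}$.

\emph{Step 2: one round.}
Take parameters as in (a) or (b). Suppose that a representation satisfies
$|e^{\kappa|x|^2}(A,B)|_{\le t}\le\mathsf K$, with $2\tau\le t\le6\tau$. We
construct another one with
\begin{equation}\label{eq:round}
|e^{\kappa|x|^2}(A,B)|_{\le t-2\sigma}\le\tau^{-1}\mathsf K+\tau^Ce^{C\kappa}.
\end{equation}
Apply Proposition~\ref{prop:local} about each point $\eta_i$ of a
$\rho$-net on the sphere of radius $t-\sigma$, where $\rho$ is a small
fixed multiple of $\sigma$. For neighbors, $Y=Z_i-Z_j$ satisfies
$\Delta_yY=A^{Z_j}-A^{Z_i}-\cW_2Y$. By Lemma~\ref{lem:division}, with the
factor $e^{\kappa|x|^2}$ understood,
\begin{equation}\label{eq:compare}
|Y|\preceq(\tau\sigma)^{-1}|A^{Z_j}-A^{Z_i}|+(g/\sigma)|Y|,\qquad
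g/\sigma\le g^2/\tau=\tau^{-2\gamma}.
\end{equation}
This holds row by row. Finitely many iterations replace $g/\sigma$ by
$\tau^{-N}$. Now apply Lemma~\ref{lem:glue}. By \eqref{eq:equiv}, the
changes of norm and the gluing cost a power of $\tau$ that is independent
of $N$. A large $N$ gives \eqref{eq:round}.

\emph{Step 3: descent.}
Suppose that $|(A,B)|_{\le t}\le e^{CJ}$, where $J=\tau^{i\epsilon}\le g$.
If $i\ge2$, use (a) with $\kappa=J\tau^{-\epsilon}$. If $i=1$, use (b).
Perform $\lceil cJ\rceil$ rounds. Since $\tau^{-cJ}e^{CJ}\le1$ for large
$\tau$, the new bound is $e^{CJ\tau^{-\epsilon}}$ in the first case and
$\tau^C$ in the second. The radius decreases by at most $3c\tau$.

Start with $J=g$. There are at most $1/\epsilon$ such stages, so for small
$c$ we reach
\[
|(A,B)|_{\le5\tau}\le\tau^C.
\]
The total number of rounds is $O(g)$. The $x$-supports therefore grow by
$O(g/\tau)$ and stay in $B_3$.

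\emph{Step 4: conclusion.}
Apply Proposition~\ref{prop:local} in case (b) with $J=4$. By
\eqref{eq:source}, $\sF/\tau\lesssim\tau^{3/2}k_0^{3/2}\lesssim\sN$, which
proves (i). In these representations the entries of degree at most one are
$O(\sN)$. They include the first $n$ rows. To prove (ii), use
\eqref{eq:compare} and Lemma~\ref{lem:glue} row by row, with $t=2\tau$ and
$\rho$ a small multiple of $\tau$.
\end{proof}

\section{Recovery of a frequency band}\label{sec:high}

We test the representation against superpositions of exact solutions of
the frozen systems. The shear modulus is estimated first.

\begin{proposition}\label{prop:high}
For all large $\tau$ and all $h\in L^\infty$ supported in $\overline B_1$,
\[
\|(P_{\le4\tau}-P_{\le2\tau})h\|_{L^\infty}
\lesssim\tau^{-\gamma/2}\bigl(\|h\|_{L^\infty}+e^{40\tau}\delta(h)\bigr).
\]
\end{proposition}

\begin{proof}
By homogeneity we may assume \eqref{eq:norm}. It suffices to estimate
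$\psi(D/\tau)h$ at one point, where $\psi$ is smooth and supported in a
small ball about a point $\xi_*/\tau$ with $2\le|\xi_*|/\tau\le8$. The
argument is translation invariant, so we take the point to be the origin.

For $\xi$ near $\xi_*$, choose a smooth homogeneous $\eta(\xi)\perp\xi$ with
$|\eta|=|\xi|/2$, and put
\[
\zeta_1=i\xi/2-\eta,\qquad \zeta_2=i\xi/2+\eta .
\]
Both vectors are null, and $\zeta_1\cdot\zeta_2=-|\xi|^2/2$. Take $(A,B)$
from Proposition~\ref{prop:global}(i), with $\eta_*=\eta(\xi_*)$. Then
\begin{equation}\label{eq:sizes}
|A^{(0)}|+|A^{(1)}|\lesssim\sN,\qquad |A^{(2)}|\lesssim\tau^{1/2}\sN,\qquad
|(1-P_{\le\tau/8})A^{(0)}|\lesssim(k_0/\tau)^{3/2}\sN,
\end{equation}
and likewise for $B$.

The frozen system is
$\cN_j^0(u,p)=(\Delta u+\varkappa_j(0)\nabla p,\Delta p)$. Its transpose
annihilates the two fields
\begin{equation}\label{eq:frozen}
\bu_j=\bigl(0,\ |\xi|^{-2}\bigr)e^{\zeta_j\cdot x},\qquad
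\bu_j=\Bigl(\mathbf a_j,\ \frac{\varkappa_j(0)}2\,\mathbf a_j\cdot x\Bigr)e^{\zeta_j\cdot x},
\qquad\mathbf a_j=\frac{\overline{\zeta_j}}{|\zeta_j|^2}.
\end{equation}
Use the same choice for $j=1,2$, and set
\[
\Psi(x,y)=\int\psi(\xi/\tau)\,\bu_1(x)\otimes\bu_2(y)\,d\xi .
\]
The spectrum of $\Psi$ lies in $|\xi|\ge\tau$. Integration by parts in $\xi$
gives, for every $N$,
\[
|\Psi^{(d)}(x,y)|\lesssim\tau^{n-2-d}\langle\tau x\rangle^{-N}
\langle\tau y\rangle^{-N}e^{\eta_*\cdot w+c'\tau|w|},
\]
and each derivative costs a factor $\tau$. Here $c'$ is as small as we wish
if the support of $\psi$ is small. By \eqref{eq:cubes},
$|\langle X,\Psi^{(d)}\rangle|\lesssim\tau^{-2-d}|X^{(d)}|$.

We have
\[
\langle F,\Psi\rangle
=\langle(\cN_1-\cN_1^0)A+(\cN_2-\cN_2^0)B,\Psi\rangle .
\]
We estimate the first term; the second is symmetric. Since
$|\varkappa_1(x)-\varkappa_1(0)|\lesssim|x|^\alpha$, the block of
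$\cN_1-\cN_1^0$ from pressure to displacement costs only
$\tau^{1-\alpha}=g$ in this pairing. By \eqref{eq:sizes} and
Lemma~\ref{lem:red}(ii), the contributions of the three degrees are at most
a constant times
\[
\begin{array}{ll}
d=2:&\tau^{-4}\bigl(\tau\cdot\tau^{1/2}+\tau g\bigr)\sN,\\[2pt]
d=1:&\tau^{-3}\bigl(\tau g+g\tau^{1/2}\bigr)\sN,\\[2pt]
d=0:&\tau^{-2}\bigl(g+\tau(k_0/\tau)^{3/2}\bigr)\sN .
\end{array}
\]
In the last line we used that
$(P_{\le\tau/8}\cV_1)(P_{\le\tau/8}A^{(0)})$ has spectrum disjoint from that
of $\Psi$, and that $\|(1-P_{\le\tau/8})\cV_1\|\lesssim g$. All three
expressions are $O(\tau^{-2}g\sN)=O(\tau^{-\gamma/2})$. By
Lemma~\ref{lem:source},
\begin{equation}\label{eq:tested}
|\langle F_0,\Psi\rangle|\lesssim\tau^{-\gamma/2}.
\end{equation}

In \eqref{eq:F0}, freeze $\tm_j$ and $\ell_j$ at the origin and drop the
derivatives of $\tm_j$. By the bound on $\Psi$, this changes
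$\langle F_0,\Psi\rangle$ by $O(\tau^{-\alpha})$. Write
\[
I(f,\psi)=\iint f(x)\,\psi(\xi/\tau)e^{i\xi\cdot x}\,d\xi\,dx .
\]
For the first choice in \eqref{eq:frozen}, only $\mathcal J$ survives, and
the result is $\frac12I(h_\mu,\psi)$. Thus
$I(h_\mu,\psi)=O(\tau^{-\gamma/2})$, uniformly for $\psi$ in a bounded set
of test functions.

For the second choice, $\Div v_j=e^{\zeta_j\cdot x}$, and the result is
\[
\frac{I(h_\lambda,\psi)}{\ell_1(0)\ell_2(0)}+I(h_\mu,\psi').
\]
Here the polynomial factors in $\tau x$ have been removed by integration by
parts in $\xi$, so $\psi'$ is a bounded test function with support in that
of $\psi$. Hence $I(h_\lambda,\psi)=O(\tau^{-\gamma/2})$ as well.
\end{proof}

\section{Exact-data uniqueness for the linear problem}\label{sec:exact}

We use two standard facts. The first is interior Schauder theory for
strongly elliptic systems in divergence form \cite[Chapter~5]{GM}. The
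second is Runge approximation: a solution near a closed ball in $B_{20}$
can be approximated on that ball by solutions in $B_{20}$. It follows by
duality from unique continuation. The latter holds for the Lam\'e system
with Lipschitz $\mu$ and bounded $\lambda$ \cite{LNUW}, and classically for
$\Div(\mu\nabla f)=0$.

In this section a \emph{solution} means a solution of $L_2u=0$ in $B_{20}$.
Let $x_0\in B_2$, and let $U$ solve the second system with coefficients
frozen at $x_0$. Solving a Dirichlet problem on $B(x_0,2\rho)$ and applying
the two facts above, we find solutions $u_\rho$ with
\begin{equation}\label{eq:blow}
\rho^{-1}u_\rho(x_0+\rho\,\cdot)\to U\quad\text{in }C^1(\overline B_1)
\text{ as }\rho\to0 .
\end{equation}

\begin{proposition}\label{prop:unique}
If $\delta(h)=0$, then $h=0$.
\end{proposition}

\begin{proof}
Normalize $\|h\|_{L^\infty}\le1$. By Proposition~\ref{prop:high}, $h$ is
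H\"older continuous. Let $L_h$ be the Lam\'e operator with coefficients $h$.
For a solution $u$, put $Tu=-\mathcal G_1L_hu$, extended by zero outside
$B_2$. Since $\mathfrak h(\Pi_1v,u)=0$ for all $v$,
\begin{equation}\label{eq:transfer}
L_1Tu=-L_hu\quad\text{in }\R^n .
\end{equation}
By Schauder theory, $Tu$ is continuous.

\emph{Step 1: $Tu(x_0)=0$ whenever $\Div u(x_0)=0$.}
The map $T$ annihilates rigid motions. So we may assume that $u(x_0)=0$ and
that $\nabla u(x_0)$ is symmetric. All coefficients in this step, except
those with the index $1$, belong to the second medium. We choose $f$ with
\begin{gather*}
\Div(\tm\nabla f)=(\lambda+\tm)\Div u+\nabla\tm\cdot u\quad\text{in }B_{18},\\
f(x_0)=0,\qquad\nabla f(x_0)=0,\qquad\nabla^2f(x_0)=-\nabla u(x_0),
\end{gather*}
bounded in $C^{2+\alpha}(\overline B_{17})$ uniformly in $\tau$.

To see that this is possible, apply the argument for \eqref{eq:blow} to
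harmonic polynomials of degree at most two. It shows that the value, the
gradient and the trace-free Hessian at $x_0$ can be prescribed within a
finite-dimensional space of solutions of $\Div(\mu\nabla f)=0$. The
solutions for $\tm$ with the same values on $\partial B_{18}$ converge to
these locally in $C^2$. So they have the same property, uniformly for large
$\tau$. Add a suitable one to the Dirichlet solution of the inhomogeneous
equation. The equation then forces $\Delta f(x_0)=0$.

Put $v=\tm(u+\nabla f)+f\nabla\tm$ and $\bu=(v,f)$. Then $\mathsf R^t\bu=u$,
and $(\cN^t\bu)_{n+1}=0$ by \eqref{eq:scalar}. Since
$\mathsf S^t\cN^t\bu=Lu=0$, it follows that $\cN^t\bu=0$. The function
$u+\nabla f$ is of class $C^{1+\alpha}$ and vanishes with its gradient at
$x_0$. Hence
\begin{equation}\label{eq:flat}
|v|+\tau^{-1}|\nabla v|+\sum_{j\le2}\tau^{-j}|\nabla^jf|
\lesssim\tau^{-1-\alpha}\langle\tau(y-x_0)\rangle^2,
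\end{equation}
with a constant depending on $u$.

Take $(A,B)$ from Proposition~\ref{prop:global}(ii), and
$\chi\in C_c^\infty(B_{17})$ equal to one on $B_{15}$. Let
\[
W(x)=\int(A+A_0)(x,y)\,\chi(y)\bu(y)\,dy .
\]
By \eqref{eq:HF}, \eqref{eq:transfer} and the decay of $B$,
\[
\cN_1W=-\mathsf R_1L_hu+O(e^{-11\tau})=\cN_1\mathsf S_1Tu+O(e^{-11\tau}).
\]
Lemma~\ref{lem:carleman} gives $W=\mathsf S_1Tu+O(e^{-\tau})$ in $\cU$. The
first $n$ rows of $A_0$ vanish. Those of $A$ are $O(\sN)$ and decay like
$e^{-\tau|x-y|}$, in the sense of \eqref{eq:cubes}. Therefore
\eqref{eq:flat} yields
\[
\Bigl(\tau^n\int_{B(x_0,1/\tau)}|Tu|^2\Bigr)^{1/2}
\lesssim\sN\tau^{-1-\alpha}=\tau^{-\gamma/2}.
\]
Letting $\tau\to\infty$ proves the claim.

\emph{Step 2: $T=0$.}
By \eqref{eq:blow} with $U(x)=x$, some solution has nonzero divergence at
any given point. Step 1 thus shows that $Tu=\mathbf g\Div u$ in $B_2$, for a
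continuous vector field $\mathbf g$ independent of $u$. Let $\zeta\ne0$ be
null and $\mathbf a\cdot\zeta=1$. With the coefficients frozen at $x_0$,
\[
U=\frac{\lambda_2+2\mu_2}{\mu_2}\,\mathbf a\,e^{\zeta\cdot x}
 -\frac{\lambda_2+\mu_2}{2\mu_2}\,\nabla\bigl(\mathbf a\cdot x\,e^{\zeta\cdot x}\bigr)
\]
solves the frozen system and has $\Div U=e^{\zeta\cdot x}$. For the
solutions \eqref{eq:blow}, the functions $Tu_\rho(x_0+\rho\,\cdot)$ converge
uniformly to $\mathbf g(x_0)e^{\zeta\cdot x}$. After rescaling, the right
side of \eqref{eq:transfer} is $O(\rho)$ in $H^{-1}(B_1)$. By Caccioppoli's
inequality we may pass to the limit, and obtain
\[
(\lambda_1+\mu_1)(x_0)\,\bigl(\mathbf g(x_0)\cdot\zeta\bigr)\,\zeta=0 .
\]
Since $\lambda_1+\mu_1>0$ and the null vectors span $\C^n$, we conclude that
$\mathbf g=0$.

\emph{Step 3: $h=0$.}
Now $L_hu=0$ for every solution. The same rescaling shows that $L_h$,
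frozen at $x_0$, annihilates the field $U$ above. This means that
$h_\lambda\mu_2=h_\mu\lambda_2$. So $h=\beta\,(\lambda_2,\mu_2)$ for a
continuous function $\beta$.

Choose a solution whose stress $\mathsf s\in C^\alpha$ is invertible near
$x_0$; this is possible by \eqref{eq:blow} with $U(x)=x$. Then
$\Div\mathsf s=\Div(\beta\mathsf s)=0$. Let $\mathsf s_\rho$ be a
mollification at scale $\rho$. For a test field $\psi$ supported near $x_0$,
put $v=\mathsf s_\rho^{-1}\psi$. Since $\Div\mathsf s_\rho=0$,
\[
0=\int\beta\,\mathsf s:\nabla v
=\int\beta\Div\psi+\int\beta\,(\mathsf s-\mathsf s_\rho):\nabla v
=\int\beta\Div\psi+O(\rho^{2\alpha-1}).
\]
Thus $\beta$ is constant in $B_2$. It vanishes outside $\overline B_1$, so
$h=0$.
\end{proof}

\section{Stability on the original domain and sharpness}

We first combine the two preceding sections. The passage to $\Omega$ then
needs only a one-sided mollifier.

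\subsection{The linear estimate}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Sum Proposition~\ref{prop:high} over dyadic $\tau$. If $k_1$ is large,
depending on $\nu$, we get
\[
\|(P_{\le k}-P_{\le k_1})h\|_{L^\infty}
\le\tfrac\nu2\|h\|_{L^\infty}+Ce^{Ck}\delta(h)\qquad(k\ge k_1).
\]
It remains to show, for each fixed $k\le k_1$, that
$\|P_{\le k}h\|_{L^\infty}\le\frac\nu2\|h\|_{L^\infty}+C\delta(h)$.

If this fails, there are media in $\mathscr E$ and functions $h_i$ with
\[
\|h_i\|_{L^\infty}=1,\qquad\delta(h_i)\to0,\qquad
\|P_{\le k}h_i\|_{L^\infty}\ge\nu/2 .
\]
Along a subsequence, the media converge locally uniformly to media in
$\mathscr E$, and $h_i\to h$ weakly-$*$. Every solution in $B_2$ for a
limiting medium is the $H^1$ limit of the solutions with the same boundary
values for the approximating media. Hence $\delta(h)=0$ for the limiting
media, and $h=0$ by Proposition~\ref{prop:unique}. Since the supports are
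bounded, $P_{\le k}h_i\to0$ uniformly. This is a contradiction.
\end{proof}

\subsection{The logarithmic estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a dilation, $\overline\Omega\subset B_1$. Choose
$\gamma=\min\{r-\frac12,s-\frac32,\frac14\}$. Extend both pairs to $\R^n$.
In a fixed neighborhood of $\overline\Omega$, the extensions satisfy the
convexity conditions with $c_0/2$. Blending them there with the constant
pair $(c_0,c_0)$ gives media in a fixed class $\mathscr E$. Put
$h=\mathbf 1_\Omega(\lambda_1-\lambda_2,\mu_1-\mu_2)$. By \eqref{eq:aless},
$\delta(h)\le C\delta$.

Since $\Omega$ is Lipschitz, there are finitely many truncated open convex
cones $\mathcal C$ such that each $x\in\Omega$ has
$x+\mathcal C\subset\Omega$ for one of them. For each cone, fix
$\varphi\in C_c^\infty(-\mathcal C)$ with integral one and with vanishing
moments of orders $1,\dots,\lceil m\rceil$. Put
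$\varphi_\rho=\rho^{-n}\varphi(\cdot/\rho)$ for $0<\rho\le1$. For the cone
attached to $x$, Taylor's formula gives
\[
|h(x)-\varphi_\rho*h(x)|\le C\rho^m .
\]
There is a dyadic $k\le C/\rho$ with
$\|(1-P_{\le k})\varphi_\rho\|_{L^1}\le1/4$. Apply Theorem~\ref{thm:linear}
with $\nu\|\varphi\|_{L^1}\le1/4$:
\[
\|\varphi_\rho*h\|_{L^\infty}\le\tfrac12\|h\|_{L^\infty}+Ce^{C/\rho}\delta .
\]
Taking the supremum over $x\in\Omega$, we conclude that
\[
\|h\|_{L^\infty}\le C_1\bigl(\rho^m+e^{C_1/\rho}\delta\bigr),\qquad0<\rho\le1 .
\]
If $\delta=0$, let $\rho\to0$. If $\delta>0$ is small, take
$\rho=2C_1/|\log\delta|$. For the remaining $\delta\le1/2$, the a priori
bound suffices.
\end{proof}

\subsection{Optimality of the exponent}

The example is a real counterpart of Mandache's angular oscillation
\cite{Ma}. Two media that differ by a small rotation have the same response
on all low angular modes.

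\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
We treat $\lambda$; the proof for $\mu$ is the same. After a translation,
$\overline B_R\subset\Omega$. Let $\theta$ be the polar angle in the
$(x_1,x_2)$-plane. Fix a nonzero real $\chi\in C_c^\infty(B_\rho)$ that is
independent of $\theta$ and vanishes near $x_1=x_2=0$. Here $\rho/R$ is a
small constant. With $(\lambda_b,\mu_b)$ the given constant pair, put
\[
\lambda_\pm=\lambda_b\pm aN^{-r}\chi\cos N\theta,\qquad\mu_\pm=\mu_b .
\]
For a small fixed $a>0$, these pairs belong to the class for all integers
$N\ge1$.

For solutions $u,u'$ of the constant system in $B_R$, define
\[
\mathfrak q_\pm(u,u')=\bigl\langle(\Lambda_\pm^{B_R}-\Lambda_b^{B_R})u,u'\bigr\rangle .
\]
The perturbed solution with the boundary values of $u$ differs from $u$ by
$O(\|u\|_{H^1(B_\rho)})$ in $H^1(B_R)$. So \eqref{eq:aless} gives
\begin{equation}\label{eq:q}
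|\mathfrak q_\pm(u,u')|\le C\|u\|_{H^1(B_\rho)}\|u'\|_{H^1(B_\rho)} .
\end{equation}

Rotations of the $(x_1,x_2)$-plane act unitarily on vector fields in
$H^1(B_R)$ and preserve the constant system. Let $u$ and $u'$ transform by
the characters $e^{ij\theta}$ and $e^{ij'\theta}$. The rotation by $\pi/N$
exchanges the two media, so
\[
\mathfrak q_\mp(u,u')=e^{i\pi(j+j')/N}\mathfrak q_\pm(u,u').
\]
Suppose that $|j|,|j'|<N/2$. If $j+j'=0$, the two values agree. Otherwise
both vanish.

Now split a general solution as $u=u^{\rm lo}+u^{\rm hi}$, where
$u^{\rm lo}$ contains the characters with $|j|<N/2$. We have shown that
$\mathfrak q_+=\mathfrak q_-$ on pairs of low parts. A vector polynomial of
degree $l$ contains only characters with $|j|\le l+1$. Hence the Taylor
series of $u^{\rm hi}$ at the origin has no terms of degree below $N/2-1$.
The interior analyticity estimates for the constant system then give
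\[
\|u^{\rm hi}\|_{H^1(B_\rho)}\le Ce^{-N}\|u\|_{H^1(B_R)},
\]
provided that $\rho/R$ is small. By \eqref{eq:q},
$\|\Lambda_+^{B_R}-\Lambda_-^{B_R}\|\le Ce^{-N}$.

The two media agree outside $B_R$. Comparing \eqref{eq:aless} on $\Omega$
and on $B_R$ therefore gives $\delta\le Ce^{-N}$. By
Theorem~\ref{thm:main}, $\delta>0$. For large $N$,
\[
\|\lambda_+-\lambda_-\|_{L^\infty}=2a\|\chi\|_{L^\infty}N^{-r}
\ge c|\log\delta|^{-r}.\qedhere
\]
\end{proof}

\end{document}
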